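\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\sea}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\mathrm{small}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\theenumi}{\roman{enumi}}

\title{An Ergodic Chaotic Sea for a Family of Plane Birational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the real dynamics of the birational maps
$$
f=f_a:(x,y)\mapsto\Big(y\,\frac{x+a}{x-1},\ x+a-1\Big)
$$
for $0<a<1$. The family was explored by Abarenkova, Angl\`es d'Auriac, Boukraa, Hassani and Maillard \cite{A1,A2,A3}. Each member preserves the two form $\eta=dx\wedge dy/(y-x+1)$. By \emph{area} we mean the invariant measure $m=|\eta|$, which is infinite and equivalent to Lebesgue measure on $\R^2$.

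The form $\eta$ has poles along three lines, and $f^2$ translates each of them. The directions of these translations single out three intervals of parameters, two of which were treated by Bedford and Diller. For $a<0$, $a\ne-1$, an open dense set of points escapes to infinity, and the remaining dynamics is essentially the golden mean subshift \cite{BD1}. For $a>1$ there are trapping regions which absorb every unbounded orbit, so that all recurrence takes place in a square \cite{BD2}. We show that the opposite happens in the third interval: almost every orbit recurs, and a single chaotic component fills most of the plane.

Call $a\in(0,1)$ \emph{exceptional} if $1/a$ or $2/(1-a)$ is an integer. For these parameters a line collapsed by $f$ eventually lands on a point of indeterminacy. They form a discrete subset of $(0,1)$ which contains the integrable values $\frac13$ and $\frac12$ (see \cite[\S9]{DF}).

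\begin{thm}\label{main1}
If $a\in(0,1)$ is not exceptional, then $f$ is conservative, and there is an invariant measurable set $\sea\subset\R^2$ with the following properties.
\begin{enumerate}
\item $f$ is ergodic on $\sea$.
\item $\sea$ has infinite area, and it has density one in the plane: the Lebesgue measure of $\sea\cap\{|p|<R\}$ is asymptotic to $\pi R^2$ as $R\to\infty$.
\item $f|_\sea$ has positive Krengel entropy. That is, the first return map to any subset of $\sea$ of finite positive area has positive metric entropy.
\item $\sea$ misses a neighborhood of the elliptic fixed point $(\frac{1-a}2,\frac{a-1}2)$.
\end{enumerate}
\end{thm}

In particular there are no trapping regions, and almost every orbit in $\sea$ is both unbounded and recurrent. Such orbits spend nearly all their time close to the poles, which makes their instability slow.

\begin{thm}\label{main2}
For almost every $p\in\sea$,
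$$
\log\|Df^n(p)\|=(\log n)^{3+o(1)}\qquad(n\to\infty).
$$
\end{thm}

So the Lyapunov exponent vanishes on $\sea$ although the entropy does not. This fits the very small exponents reported in \cite{A1,A3}.

A chaotic sea surrounding elliptic islands is the familiar picture of an area preserving map, but it has seldom been proved. It is known for specially designed maps \cite{W,P,Be} and for suitable perturbations of a given one \cite{BT}. Very recently OpenAI \cite{O} proved that the standard map has positive metric entropy for all sufficiently large parameters, and Slijep\v cevi\'c \cite{S} made this effective, with threshold $\exp(2^{50000})$. Those papers work in a regime where the map expands strongly on almost all of phase space. In Theorem \ref{main1} no parameter is large, and the sea is ergodic. We do not treat the exceptional parameters, and we do not know whether $\R^2-\sea$ has finite area.

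The proof starts from the fact that $f$ induces a strongly hyperbolic map near the poles. Under this map the logarithm of the distance to the poles performs a centered random walk. Walks of this kind are familiar from the study of Fermi acceleration (see e.g.\ \cite{D,DD}). The walk keeps returning to a region where we know nothing about $f$, and a visit there might undo all earlier expansion. Our main estimate, Theorem \ref{peaks}, says that $k$ such visits can typically cancel only about $k^{2.9}$ units of logarithmic growth. In the course of $k$ visits, however, the walk makes an excursion with growth about $k^3$.

One important idea is taken from \cite{O}: cancellation is rare because it forces nonlinear terms from the past and the future to agree at matched scales. Proposition \ref{rare} is a version of this for our maps. The multiscale argument of \cite{O,S} is not available here, and it is replaced by Theorem \ref{peaks} and Section \ref{climb}. We quote no results from those papers.

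\section{Background}

From now on $a\in(0,1)$ is not exceptional, $b=1-a$ and $g=f^2$. The letters $c,C$ denote positive constants which may change from line to line. We use the coordinates $X=x-\frac12$, $Y=y+\frac12$ and put $Z=Y-X$. With $\mu(X)=(X+\frac12+a)/(X-\frac12)$ we have
\begin{equation}\label{f}
f(X,Y)=\big((Y-\tfrac12)\mu(X)-\tfrac12,\ X+a\big),\qquad Z\circ f=-\mu(X)Z .
\end{equation}
The involution $\sigma(X,Y)=(-Y,-X)$ conjugates $f$ to $f^{-1}$.

Compactify $\R^2$ as a torus, and let $\Gamma$ be the union of the three polar lines of $\eta$. They meet at $(\infty,\infty)$. Near each line we use the coordinates $(T,\zeta)$ in the following table.
$$
\begin{array}{c|c|c|c|c|c}
\text{line}&T&\zeta&\kappa&\chi&e^{\psi(T)/\kappa}\\ \hline
Z=0&X/2a&Z&2a&\mu(X)\mu(X+a)&
\left|\frac{\sin\pi(2T-1/2a)}{\sin\pi(2T+1/2a)}\right|\\[5pt]
Y=\infty&-X/b&1/Z&b&1/\mu(X)&
\left|\frac{\sin\pi(T-3/2b)}{\sin\pi(T+1/2b)}\right|\\[5pt]
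X=\infty&-Y/b&1/Z&b&1/\mu(Y-1)&
\left|\frac{\sin\pi(T-1/2b)}{\sin\pi(T+3/2b)}\right|
\end{array}
$$
In each case $\eta=\kappa\,dT\wedge d\log|\zeta|$, and the linearization of $g$ along the line is $g_0(T,\zeta)=(T+1,\chi(T)\zeta)$. The last column defines a function $\psi$, which by the product formula for the sine satisfies
\begin{equation}\label{psi}
\psi(T)=-\kappa\sum_{|k|\le n}\log|\chi(T+k)|+O(1/n).
\end{equation}
Let $\Sigma\subset[0,1]$ consist of $0$, $1$ and the singular points of $\psi$. Since $a$ is not exceptional, the two sines never cancel, and we have the following facts.
\begin{itemize}
\item On $[0,1]$, $\psi$ has mean zero and exponential tails, and it is unbounded above and below.
\item $G=1/\psi'$ has the form $A_0+A_1\cos(\nu T+\phi_0)$, with $A_1\neq0$ and $\nu\in\{2\pi,4\pi\}$. Hence $c\le|\psi'|\le C/\dist(T,\Sigma)$ on $[0,1]$.
\item $\prod_k\chi(T+k)$ takes both signs. So an orbit traveling along a line may end up on either side of it.
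\end{itemize}

The finite fixed point of $f$ has eigenvalues $\exp(\pm2i\arctan\sqrt a)$, so it has no resonance of order at most four. Its first Birkhoff coefficient, which depends only on the $3$-jet, is a non-zero multiple of $3a-1$ \cite[Proposition 5.1]{BD2}. By Moser's twist theorem \cite{SM}, it lies in the interior of a bounded invariant disk. Therefore (iv) in Theorem \ref{main1} will follow from (i) and (ii). For ergodic theory with an infinite measure we refer to \cite{Aa,K}.

\section{Behavior near the poles}

Put
$$
J=(1+a)\log|XY|-2a\log|Z|,\qquad r=1/\min(|X|,|Y|).
$$
By \eqref{f}, at complex points where $r$ is small, $g$ changes $\log X$, $\log Y$ and $\log Z$ by their derivatives along the vector field
$$
\dot X=(1+a)X/Y-b,\qquad\dot Y=(1+a)Y/X-b,
$$
up to errors $O(r^2)$. This field has $J$ as a first integral.

The lines $XYZ=0$ cut the plane into six sectors. In a given sector let $l_1,l_2$ be the absolute values of the two linear forms vanishing on its sides, and let $q=\log(l_1/l_2)$. In a suitable order we have $\dot q=2(l_1+l_2)/|XY|\asymp r$. By homogeneity $1/\dot q=e^{J/2}\phi(q)$. At each end, $\phi$ is $e^{-\kappa|q|/2}$ times a non-vanishing analytic function of $e^{-|q|}$, where $\kappa$ belongs to the corresponding polar line. The hypothesis $0<a<1$ says that every $\kappa$ is positive. Thus the flow crosses the sector from one line to the other, and $\tau=\int\phi$ is finite. Set
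$$
T^+=e^{J/2}\int_{-\infty}^q\phi,\qquad T^-=T^+-\tau e^{J/2}.
$$
Then $\dot T^\pm=1$. Also $T^+=T(1+O(e^{-|q|}))$ near the first line, and the same holds for $T^-$ near the second.

Where $T^+\le0.9\,\tau e^{J/2}$, we have $T^+\asymp1/r$. There the coordinates $(\log T^+,J)$ and $(\log l_1,\log l_2)$ are related by maps with bounded derivatives on complex balls of fixed radius. So on such balls, for large $T^+$,
\begin{equation}\label{half}
T^+\circ g=T^++1+O(1/T^+),\qquad J\circ g=J+O(1/(T^+)^2).
\end{equation}
The same holds for $T^-$ where $|T^-|\le0.9\,\tau e^{J/2}$.

Along a line we compare $g$ with $g_0$. The errors in $T$ and $\log\zeta$ for one step are $O(|\zeta|)$ times a power of $|T|$ or of the inverse distance to the zeros and poles of $\chi$. Products of $\chi$ along orbits are bounded by such powers too. Hence there is $\delta>0$ such that the following holds for large $\Lambda$.
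\begin{itemize}
\item[($*$)] Suppose that a segment of a $g_0$-orbit starts with $|\zeta|\le Ce^{-\Lambda/2}$, has $|T|\le2e^{\delta\Lambda}$, and stays $\frac12e^{-\delta\Lambda}$ away from the zeros and poles of $\chi$. Then the $g$-orbit follows it to within $O(e^{-\Lambda/4})$ in $T$ and $\log\zeta$.
\end{itemize}

Near a line, $J$ has the leading part $J_0=-\kappa\log|\zeta|+\kappa'\log|T|+\mathrm{const}$, and $g_0$ changes $J_0$ by $O(T^{-2})$. Fix a large integer $n_*$. Near $T=-n_*$ define the coordinates
$$
t=T+n_*,\qquad I=\lim_{n\to\infty}J_0\circ g_0^{-n}.
$$
We call $I$ the \emph{level}. It is $-\kappa\log|\zeta|$ plus an analytic function of $T$, so $dt\wedge dI=\omega$, where $\omega=-\eta$.

Fix a large $I_0$. The set $\{t\ge0>t\circ g^{-1},\ I>I_0\}$ has one part on each side of each line. These six \emph{entry sections} $E_1,\dots,E_6$ are strips $0\le t<1+O(e^{-I/4})$. Their images under $\sigma$ are the \emph{exit sections}, with coordinates $t^+=1-t\circ\sigma$ and $I^+=I\circ\sigma$. Again $dt^+\wedge dI^+=\omega$.

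An orbit near $\Gamma$ alternates between a \emph{kick}, from an entry section to an exit section of the same line, and a \emph{corner passage}, from there to an entry section of the next line. Fix a small $c_0$. Let $\rho(t)=c_1\dist(t,\Sigma)$, with $c_1$ so small that $\psi$ varies by less than $c_0/10$ on the complex disk of radius $4\rho(t)$ about $t$. From ($*$) and \eqref{psi} we obtain the kick.

\begin{prop}\label{kick}
Let $(t_*,I_*)$ be a point of an entry section with $\dist(t_*,\Sigma)\ge e^{-\delta I_*}$. On the polydisk $|t-t_*|<4\rho(t_*)$, $|I-I_*|<c_0$, the map $g^{2n_*-1}$ is given by
$$
(t^+,I^+)=(t,\ I+\psi(t))+O(e^{-I_*/4}).
$$
\end{prop}

\begin{prop}\label{corner}
For each exit section and each $I_*>I_0$ there are holomorphic functions
$$
J=I^++O(e^{-cI_*}),\qquad s=-\tau e^{J/2}+O(I_*)
$$
on the polydisk $|t^+|<5$, $|I^+-I_*|<c_0$ with the following property. A point of the section with $|I^+-I_*|<c_0/2$ arrives at the point $(t,I)$ of the next entry section determined by
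\begin{equation}\label{arrive}
(s,J)=(t+\beta(I),\ I)+O(e^{-cI_*}).
\end{equation}
The right side is a holomorphic map on $|t|<5$, $|I-I_*|<c_0$, which depends on the number of iterates used, and $\beta'=O(I_*)$.
\end{prop}

\begin{proof}
Let $n_1=\lfloor e^{\delta I_*}\rfloor$. By ($*$), the map $g^{n_1}$ is given by
$$
(T^+,J)=(t^++n_1+n_*-1,\ I^+)+O(e^{-cI_*}).
$$
Now sum \eqref{half}. Any further iterate $g^n$ with $n\le0.8\,\tau e^{I_*/2}$ is defined on a polydisk of radii $cn_1$ and $2c_0$, and has the form $(T^++n+O(I_*),\,J+O(1/n_1))$. By Cauchy's estimate, the term $O(I_*)$ varies by $O(I_*/n_1)$ when $T^+$ varies by a bounded amount.

So for $n$ between $0.2$ and $0.8$ times $\tau e^{I_*/2}$, the map $g^n$ takes $(t^+,I^+)$ to
$$
(T^+,J)=(t^++n+\tilde\beta(I^+),\ I^+)+O(e^{-cI_*}),\qquad\tilde\beta=O(I_*).
$$
In the same way, the iterates $g^{-n'}$ from the entry section have the form on the right of \eqref{arrive} in the coordinates $(T^-,J)$. Fix $n$ near $\frac12\tau e^{I_*/2}$, and take for $s$ and $J$ the functions $T^-\circ g^n-n$ and $J\circ g^n$.
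\end{proof}

The proof also shows that a passage at level $I$ takes about $\tau e^{I/2}$ iterates, and that any part of it has derivative at most $e^{CI}$. Every point with $r$ small and $J$ large lies on a passage of level $J+O(1)$. Conjugating by $\sigma$, we obtain \emph{mirror} versions of both propositions for $g^{-1}$. In these, entry and exit coordinates are exchanged, and $\psi,\tau$ are replaced by $-\psi,-\tau$.

Call a point of an entry section \emph{ordinary} if $I\ge2I_0$ and $\dist(t,\Sigma)\ge e^{-\delta I}$. We take $\delta$ so small that $|\psi(t)|<I/3$ at such points. Delete from $\R^2-\Gamma$ the intermediate points of the kicks of ordinary points, and all points of corner passages except the last. Call the remaining set
$$
\Omega=\Omega_0\cup E_1\cup\dots\cup E_6,
$$
and let $F:\Omega\to\Omega$ be the first return map of $g$. It is invertible almost everywhere and preserves area. A step of $F$ is a kick followed by a passage, or $g$ followed by a passage, or just $g$.

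On $\Omega_0$ we use the coordinates $(\log|Z|,X)$, and we put $I=0$. A point near $\Gamma$ lies in $\Omega_0$ only if $T$ is bounded and within $|\zeta|^c$ of $\Sigma$ modulo $1$. So the part of $\Omega_0$ within $e^{-\Lambda}$ of $\Gamma$ has area $O(e^{-c\Lambda})$, and $m\{I\le H\}=O(H)$.

Our estimates involve a large threshold $w$. We fix an exponent $A$ and consider only levels and lengths of orbits up to $w^A$. How large $w$ must be depends on $A$. Put $\ell=w^{1/3}$. A quantity is \emph{small} if it is $O(e^{-cw})$ and \emph{moderate} if it is $O(e^{C\ell})$. Thus powers of $w$ are moderate. A set is \emph{negligible} if its area is $O(e^{-w^c})$. A point is \emph{high} if $I\ge w$ and \emph{low} otherwise, and its \emph{weight} is $w(z)=\max(I(z),w)$.

\begin{lem}\label{regular}
There is a constant $C_0\ge1$ such that all points $z$ of level at most $w^A$, outside a negligible set, are \emph{regular} in the following sense.
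\begin{enumerate}
\item $|I(F^{\pm1}z)-I(z)|\le\sqrt w$.
\item On the ball of radius $e^{-C_0w(z)}$ about $z$, the maps $F^{\pm1}$ are restrictions of holomorphic maps with first and second derivatives at most $e^{C_0w(z)}$. The intermediate iterates of $f$ have derivatives at most $e^{C_0w(z)}$ as well.
\item If $z$ is high, then $\dist(t,\Sigma)\ge e^{-\ell}$ at $z$ and at $F^{\pm1}z$.
\end{enumerate}
\end{lem}

\begin{proof}
Discard $z$ if one of $z,F^{\pm1}z$ lies in an entry section with $\dist(t,\Sigma)<e^{-\ell}$, or in $\Omega_0$ within $e^{-\ell}$ of $\Gamma$. This set is negligible, because ordinary steps change the level by a bounded factor and the other points of $\Omega$ have exponentially small tails. A remaining step with an end above level $C\ell$ is ordinary, and Propositions \ref{kick} and \ref{corner} apply to it.

Any other step consists of boundedly many iterates of the rational map $f$ and at most one passage of level $O(\ell)$. At distance at least $e^{-C\ell}$ from $\Gamma$, the critical lines of $f^{\pm1}$ and the boundaries of the sets used to define $F$ have total length at most $e^{C\ell}$. Discard the steps that pass within $e^{-C'\ell}$ of these curves, with $C'$ large. For those left, (ii) holds with $e^{O(\ell)}$ in place of $e^{C_0w(z)}$.
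\end{proof}

\section{A random walk}

Call a tangent vector $v=(\delta t,\delta I)$ \emph{flat} if $\delta I/\delta t$ is small.

\begin{lem}\label{hyp}
Let $v$ be a tangent vector at a high regular point $(t,I)$.
\begin{enumerate}
\item $\max(|DFv|,|DF^{-1}v|)\ge e^{I/3}|v|$.
\item If $|DFv|\le|v|$, then $\delta I=-\psi'(t)\,\delta t\,(1+\sm)$. If $|DF^{-1}v|\le|v|$, then $v$ is flat.
\item If $v$ is flat, so is $DFv$. Up to a factor $1+\sm$, both $ds(v)$ and the $t$-component of $DFv$ equal
\begin{equation}\label{expand}
-\tfrac\tau2\,e^{(I+\psi(t))/2}\,\psi'(t)\,\delta t .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Put $K=\frac\tau2e^{(I+\psi(t))/2}=e^{I/2+O(\ell)}$. By Section 3 and Cauchy's estimates,
$$
dJ(v)=\delta I+\psi'\delta t+\sm\cdot|v|,\qquad
ds(v)=-K(1+\sm)\,dJ(v)+\text{moderate}\cdot|v|.
$$
The map \eqref{arrive} and its inverse have moderate derivatives. This gives (iii) and the first half of (ii), and the mirror statement gives the second half. For (i), note that $|\psi'|\ge c$ implies $\max(|\delta I|,|\delta I+\psi'\delta t|)\ge c|v|$.
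\end{proof}

Along a run of high regular points, therefore, the length of a vector first decreases and then increases. It changes by a factor of at least $e^{I/3}$ at every step but one. Part (iii) is also valid at complex points of the polydisks in Section 3.

\begin{lem}\label{disks}
Let $z_0,\dots,z_n$ be an orbit of high regular points. Let $z(h)$, $|h|<r$, be a holomorphic disk within distance $1$ of $z(0)=z_0$, such that $z'(0)$ is flat and $r|z'(0)|\ge e^{-C'I(z_0)}$. Write $t_j(h)$ for the $t$-coordinate of $F^jz(h)$, and put
$$
\xi_j=t_j',\qquad L_j=|\xi_j(0)|,\qquad\rho_j=\rho(t_j(0)).
$$
There are $C''$ and $N$, depending only on $C'$, such that on the disk
$$
|h|<\min\big(e^{-C''I(z_0)}/L_0,\ \rho_j/L_j\big)
$$
the curve $F^jz(h)$ is flat and $\xi_j=\xi_j(0)(1+\sm)$. For $j\ge N$ the minimum equals $\rho_j/L_j$. Moreover, $L_{j+1}/L_j=e^{I(z_j)/2+O(\ell)}$.
\end{lem}

\begin{proof}
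For $j=0$ use Cauchy's estimate. On the disk for $j+1$, the function $t_j$ varies by a small amount, so the factor in \eqref{expand} is constant up to $1+\sm$. These errors add up over at most $w^A$ steps. The last two assertions follow from \eqref{expand}.
\end{proof}

A \emph{standard curve} is a flat graph across an entry section, carrying a probability density that is constant up to a factor $1+\sm$. Let $U_n$ be independent and uniform on $[0,1]$. Define a Markov chain by $W_{n+1}=W_n+\psi_{i_n}(U_n)$, where $\psi_i$ is the function $\psi$ belonging to $E_i$, and $E_{i_{n+1}}$ is the section reached from $t=U_n$ in $E_{i_n}$. Then $W_n$ is a martingale.

\begin{lem}\label{walk}
A random point $z$ on a standard curve can be coupled with this chain so that the following holds outside an event of probability $O(e^{-c\ell})$. For $n\le w^A$, until the orbit first becomes low, $F^nz\in E_{i_n}$ and $|I(F^nz)-W_n|\le1$.
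\end{lem}

\begin{proof}
Remove the $e^{-\ell}$-neighborhood of $\Sigma$ from the curve. By Lemma \ref{hyp}(iii), $F$ cuts the rest into pieces of small length and maps each of them onto a standard curve, apart from boundedly many end pieces. On each piece the new level is $I+\psi(t)$ up to a small error. Now iterate, conditioning on the piece. All errors add up over at most $w^A$ steps.
\end{proof}

\begin{cor}\label{facts}
Fix $\eps\in(0,1)$. Let $H$ be large, $w=H^\eps$ and $A=10/\eps$.
\begin{enumerate}
\item The set of points with $H/4\le I\le2H$ whose level changes by $H/10$ within $H^{2-\eps}$ steps is negligible.
\item On a standard curve with level in $[H/2,H]$, a proportion at least $cH^{-\eps}$ of the points reach level $H^{1+\eps}$ before falling to $H/4$.
\item On a standard curve with level in $[H,2H]$, all but a proportion $O(H^{-2})$ of the points fall to level $H/4$. All but a proportion $O(H^{-\eps})$ do so after at most $H^{1+\eps}$ visits to $\{H\le I\le H+1\}$.
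\end{enumerate}
\end{cor}

\begin{proof}
It suffices to consider $W_n$. Its increments have exponential tails and variance bounded below. So its exit time from an interval of length $\Lambda$ has exponential tails on the scale $\Lambda^2$, and the mean overshoot is $O(\log\Lambda)$. Now (i) is the exponential martingale inequality, applied on horizontal lines. Optional stopping gives (ii), and on the interval $[H/4-1,H^3]$ it gives the first half of (iii). Finally, $\min(W_n,H)$ is a supermartingale which loses at least $c$ in the mean at each visit to $[H-1,H+2]$. Hence the expected number of visits is $O(H)$.
\end{proof}

\begin{thm}\label{conservative}
The maps $F$, $g$ and $f$ are conservative.
\end{thm}

\begin{proof}
Let $V_H$ be the set of points in $\{I\le H\}$ that never return to $\{I\le H\}$. Apart from a negligible set, $F(V_H)$ consists of points with $H<I\le2H$ that never fall to level $H$. So $m(V_H)=O(1/H)$ by Corollary \ref{facts}(iii).

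Fix $H_1$, and consider the points of $V_{H_1}$ whose level tends to infinity. For $H>H_1$, the last visit to $\{I\le H\}$ maps them injectively into $V_H$ and preserves area. Hence they form a null set, and so do all points whose level tends to infinity. On the other hand, almost every point of a wandering set visits each set of finite area only finitely often.
\end{proof}

\section{Cancellations}

Let $z_0,z_1,\dots$ be an orbit of regular points, with weights $w_j$. For a unit vector $v$ at $z_0$ put
$$
v_j=DF^jv,\qquad\lambda_j=\log|v_j|,\qquad D_j=-\min_{i\le j}\lambda_i,\qquad R_j=\lambda_j+D_j .
$$
We call $D_j$ the \emph{depth} and $R_j$ the \emph{rise}. A \emph{descent} is a run of high times along which $\lambda$ decreases. A \emph{peak of height} $P>0$ is a triple of times $n^-<o<n^+$ such that $\lambda_o=\max_{[n^-,n^+]}\lambda$ and $\lambda_{n^\pm}\le\lambda_o-P$. By Lemma \ref{hyp}(i), the time $o$ is low. The aim of this section is the following.

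\begin{thm}\label{peaks}
There is a negligible set with the following property. Suppose that an orbit segment, with length and levels at most $w^A$, avoids this set. Then for every vector $v$, each peak with $k$ low times in $(n^-,n^+)$ has height at most $Cwk^{2.9}$.
\end{thm}

We first control nearby orbits using only Lemma \ref{regular}(ii). Write a vector at $z_j$ as $pv_j+qv_j^*$, where $v_j^*\perp v_j$ and $\omega(v_j,v_j^*)=1$. Thus $|v_j^*|=1/|v_j|$. In these coordinates $DF(z_j)$ is
\begin{equation}\label{shear}
(p,q)\mapsto(p+b_jq,\ q),\qquad|b_j|\le e^{2C_0w_j}|v_j|^{-2}.
\end{equation}
Put $B_j=\sum_{i\le j}e^{2C_0w_i}|v_i|^{-2}$. Then $B_j\ge e^{2D_j}$ and $B_j|v_j|^2\ge1$. A \emph{tube} is a sequence of complex balls about the points $z_j$ whose radii $\delta_j$ satisfy
\begin{equation}\label{tube}
\sum_je^{2C_0w_j}B_j|v_j|^2\delta_j\le\tfrac1{100}.
\end{equation}

\begin{lem}\label{tubelem}
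Let $(p_j,q_j)$ be the difference of two orbits that stay in a tube for $j<n$, or a tangent vector along one such orbit. If $|p_0|\le B_0|q_0|$, then for $j\le n$
$$
|q_j-q_0|\le\tfrac1{10}|q_0|,\qquad|p_j|\le3B_j|q_0| .
$$
In particular the vector has length at most $5B_j|v_j||q_0|$.
\end{lem}

\begin{proof}
Step $j$ acts by a linear map within $e^{C_0w_j}\delta_j$ of $DF(z_j)$. Let $\epsilon_j$ be the $j$th term of \eqref{tube}. By induction, the deviation from \eqref{shear} changes $q$ by at most $6\epsilon_j|q_0|$ and $p$ by at most $6\epsilon_j|v_j|^{-2}|q_0|$. So $|p_{j+1}-p_j|\le2e^{2C_0w_j}|v_j|^{-2}|q_0|$. Now sum.
\end{proof}

Put $C_1=40C_0$. We say that $n_0$ is a \emph{launch time} if
\begin{equation}\label{launch}
R_{n_0}=0,\qquad D_j+5R_j+C_1w_j\le D_{n_0}+2C_1w_{n_0}\quad\text{for all }j\le n_0 .
\end{equation}
Along a descent with $R_j=0$ the quantity $D_j+2C_1w_j$ increases. So if a descent starts with a launch time, all its times are launch times.

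Choose a coordinate vector $e$ at $z_0$ with $|\omega(v,e)|\ge\frac12$. Let $e'$ be the other one, with the sign chosen so that $\omega(e,e')=1$. Consider the line $z(h)=z_0+he$, and use the notation $t_j,\xi_j,L_j,\rho_j$ of Lemma \ref{disks}. The \emph{slope} of a vector $u$ at $z(h)$ is the number $\theta(u)$ for which $u$ is parallel to $e'-\theta(u)e$. Let $s_j$ be the function $s$ for the step from $z_{j-1}$ to $z_j$, pulled back to time $0$. The kernel of $ds_j$ has slope $\theta_j(h)=\partial_{e'}s_j/\partial_es_j$.

\begin{lem}\label{launchlem}
There is a constant $N_1$ such that the following holds when $[n_0,n]$ is a descent, $n_0$ is a launch time, and $n_0+N_1\le j\le n$.
\begin{enumerate}
\item $\log L_j=D_j+O(\ell)$. On $|h|<\rho_j/L_j$ the curve $F^jz(h)$ is flat and $\xi_j=\xi_j(0)(1+\sm)$. There the level at each time up to $j$ is constant up to a small error.
\item On $|h|<\rho_{j-1}/2L_{j-1}$ we have $|\theta_j^{(k)}|\le e^{C\ell}L_{j-1}^{k-2}$ for $10\le k\le14$.
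\item Let $h$ be real with $|h|<\rho_{j-1}/L_{j-1}$, and let $F^jz(h)$ be regular. If $u$ is a vector at $z(h)$ with $|DF^{j+1}u|\le|DF^ju|$, then
$$
\theta(u)=\theta_j(h)+\frac{G(t_j(h))+M+\sm}{\xi_j(h)^2}.
$$
Here $M$ is moderate, and it can be taken constant on $|h|<\rho_j/L_j$.
\end{enumerate}
The same holds for $F^{-1}$ in exit coordinates, with $-G$ in place of $G$.
\end{lem}

\begin{proof}
Put $r_j=\exp(-\max_{i\le j}(D_i+4R_i+\frac12C_1w_i))$. We claim that the radii $\delta_i=5r_jB_i|v_i|$, $i\le j$, form a tube. Indeed,
$$
e^{2C_0w_i}B_i^2|v_i|^3\le(i+1)^2\max_{l\le i}\exp(D_l+4C_0w_l+3R_i+2C_0w_i),
$$
and since $D_l\le D_i$, the exponent is at most
$$
\tfrac14(D_l+16C_0w_l)+\tfrac34(D_i+4R_i+3C_0w_i).
$$
The spare multiple of $w$ in $r_j$ absorbs the polynomial factors. By Lemma \ref{tubelem} and induction on $i$, the orbits of the points $z(h)$, $|h|<r_j$, stay in this tube.

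Let $e_j,e_j'$ be the images of $e,e'$ at time $j$, and put $\vartheta_j(h)=q(e_j')/q(e_j)$. We have $|q(e_j)|\ge\frac14$. The linear map \eqref{shear} preserves $q$, and $F$ preserves $\omega$. So \eqref{tube} gives
$$
|\vartheta_{j+1}-\vartheta_j|\le Ce^{2C_0w_j}|v_j|^2\delta_j\le C/B_j\le Ce^{-2D_j}\qquad\text{on }|h|<r_j .
$$
For $k\ge10$ we have $4k\le5(k-2)$, and therefore
$$
e^{-2D_j}r_j^{-k}\le\exp\big((k-2)\max_{i\le j}(D_i+5R_i+C_1w_i)\big).
$$
By \eqref{launch} and Cauchy's estimate, for $10\le k\le14$,
\begin{equation}\label{crude}
|\vartheta_{n_0}^{(k)}|\le e^{(k-2)D_{n_0}+Cw_{n_0}}\qquad\text{on }|h|<r_{n_0}/2 .
\end{equation}

It also follows from \eqref{launch} that $r_{n_0}\ge e^{-D_{n_0}-Cw_{n_0}}$ and $|e_{n_0}|\le e^{D_{n_0}+Cw_{n_0}}$. At $h=0$ we have $|e_j|\ge\frac12e^{D_j}$ along the descent. So $|e_j|$ begins to grow after boundedly many steps. Advancing $n_0$, we may assume by Lemma \ref{hyp}(ii) that $e_{n_0}$ is flat. Now Lemma \ref{disks} applies at time $n_0$. The vectors $e_j$ and $v_j$ make an angle at least $c$, and (i) follows.

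For (ii), write $\theta_j$ as a telescoping sum starting from $\vartheta_{n_0}$. For $n_0<i<j$,
$$
|\theta_{i+1}-\theta_i|=\frac{|ds_i\wedge ds_{i+1}(e,e')|}{|\partial_es_i\,\partial_es_{i+1}|}\le e^{C\ell}L_i^{-2}
$$
on the disk that Lemma \ref{disks} provides for time $i$. The same bound, with $i=n_0$, holds for $\theta_{n_0+1}-\vartheta_{n_0}$. By Cauchy's estimate, the boundedly many terms whose disk is smaller than $\rho_i/L_i$ satisfy \eqref{crude}. For large $N_1$ that bound is less than $L_{j-1}^{k-2}$. The other terms have $k$th derivative at most $e^{C\ell}L_i^{k-2}$.

For (iii), take $u=e'-\theta(u)e$ and $u_j=DF^ju$. Then $\omega(e_j,u_j)=1$. By Lemma \ref{hyp}(ii), $u_j=(-G(t_j),1)/\xi_j$ up to a small relative error. So \eqref{arrive} gives $ds(u_j)=(-G(t_j)+\beta'+\sm)/\xi_j$. On the other hand, $ds(u_j)=(\theta_j-\theta(u))\,\xi_j\,(1+\sm)$. Take $M=-\beta'$.
\end{proof}

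Let $N_2=N_1+10$. Call a point \emph{cancelling} if there are a unit vector $v$ there and a number $\Delta>0$ such that the following holds for both $F$ and $F^{-1}$. If $n$ is the first time with $D_n\ge\Delta$, then $[n-N_2,n+N_2]$ is a descent that starts with a launch time. The orbit is required to be regular up to time $n+N_2\le w^A$.

\begin{prop}\label{rare}
The set of cancelling points is negligible.
\end{prop}

\begin{proof}
We sort the cancelling points into classes according to $e$, the times involved, and the alternatives below. The number of classes is a power of $w$. Suppose each point of some set lies on a segment in the direction $e$ in which that set has relative length $O(e^{-w^c})$. Then the set is negligible, by the covering lemma on lines and Fubini's theorem. We will obtain such bounds from the usual sublevel estimate:
\begin{itemize}
\item[($**$)] If $|\Theta^{(k)}|\ge\alpha$ on an interval, then the set where $\Theta$ is within $\alpha'$ of a given value has length at most $C_k(\alpha'/\alpha)^{1/k}$.
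\end{itemize}
Mark forward objects by $+$ and backward objects by $-$. Assume that the level at time $n^+$ is at most the level at time $n^-$. The other case is the same.

\smallskip
\emph{Step 1: the scales must match.} Fix $c'>0$ much smaller than the exponents in our small errors. For $j\in\{n^+,n^++1,n^++2\}$, let $i$ be the first backward time in the descent with $L_i^-\ge e^{-c'w}L_j^+$. Then $|i-n^-|\le6$. There are two alternatives. If $L_i^->e^{c'w}L_j^+$, put $L=L_j^+$. Otherwise put $L=\max(L_j^+,L_i^-)$.

Rescale $h$ by $L$. Let $t_\pm$ and $\xi_\pm$ be the coordinates at times $j$ and $i$ and their rescaled derivatives, at $h=0$. Put
$$
G_\pm(h)=G(t_\pm+\xi_\pm h)/\xi_\pm^2,
$$
where $G$ is the function belonging to the section in question. In the first alternative put $G_-=0$ instead.

Lemma \ref{launchlem}(iii) gives two expressions for the slope of the cancelling vector. Equating them, we see that all points of the class with $|h|\le ce^{-\ell}$ satisfy
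$$
\Theta(h):=L^2(\theta_j^+-\theta_i^-)+G_+(h)+G_-(h)=\mathrm{const}+O(e^{-c'w}).
$$
By Lemma \ref{launchlem}(ii), the derivatives of orders $10$ to $14$ of the first term are $O(e^{-c'w})$. Those of $G_\pm$ are bounded. Put $\alpha_1=e^{-w^{2/3}}$. If $|\Theta^{(k)}(0)|\ge\alpha_1$ for some $10\le k\le13$, then ($**$) applies on an interval of length $c\alpha_1$. So outside a negligible set,
$$
(G_++G_-)^{(k)}(0)=O(\alpha_1),\qquad10\le k\le13 .
$$
Now $G_\pm^{(k+2)}=-(\nu_\pm\xi_\pm)^2G_\pm^{(k)}$ for $k\ge1$. For the sign with $|\xi_\pm|=1$, the tenth and eleventh derivatives cannot both be near zero. This excludes the first alternative, and it gives
\begin{equation}\label{match}
|\nu_+\xi_+|=|\nu_-\xi_-|+O(\alpha_1),\qquad(G_++G_-)^{(k)}(0)=O(\alpha_1)\quad(k=1,2,3).
\end{equation}
In particular $|\xi_\pm|\asymp1$, and the three values of $j$ correspond to three consecutive values of $i$.

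\smallskip
\emph{Step 2: they cannot keep matching.} Let $j$ be one of the first two values. By \eqref{expand} and its mirror version, on the interval $|h|\le ce^{-\ell}$ the function $\log|\xi^+_{j+1}/\xi^-_{i+1}|$ differs by a small amount from a function $\Xi$ with
$$
\Xi'=\frac{1/(2\xi_+)-G_+'}{G_+}+\frac{1/(2\xi_-)+G_-'}{G_-}.
$$
The derivatives of $\Xi$ up to order four are moderate. By \eqref{match} for $j+1$, at the remaining points of the class $\Xi$ is within $O(\alpha_1)$ of $0$ or $\pm\log2$. Put $\alpha_2=e^{-\sqrt w}$. Using ($**$) again, we may discard a negligible set and assume that $\Xi',\Xi'',\Xi'''$ are $O(\alpha_2)$ at $0$.

Let $\varkappa=G_+(0)+G_-(0)$. By \eqref{match}, up to $O(\alpha_1)$ in the $2$-jet at $0$,
$$
G_+G_-\,\Xi'=\frac\varkappa{2\xi_+}+\Big(\frac1{2\xi_-}-\frac1{2\xi_+}\Big)G_+-\varkappa\,G_+' .
$$
The first two derivatives of this are $O(\alpha_2)$. That is a linear system for $\frac1{2\xi_-}-\frac1{2\xi_+}$ and $\varkappa$, with determinant $(\nu_+\xi_+G_+')^2+(G_+'')^2\asymp1$. So both quantities are $O(\alpha_2)$.

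It follows that $\xi_+$ and $\xi_-$ have the same sign. Since $|G_\pm(0)|\ge ce^{-\ell}\gg\alpha_2$, it also follows that $\psi'$ has opposite signs at $t_+$ and $t_-$. Formula \eqref{expand} has the same sign as its mirror version, because both $\tau$ and $\psi$ are reversed. Hence $\xi^+_{j+1}$ and $\xi^-_{i+1}$ have opposite signs. For $j=n^+$ this contradicts what we have just proved for $j=n^++1$. So no points remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{peaks}]
We exclude the irregular and the cancelling points. Let $p=2.9$ and $w_*=C_2w$, with $C_2$ large in terms of $C_1$ and $N_2$. Put $W=100w_*$ and $W'=W/0.98$. We prove that $P\le W'k^p$, by induction on $n^+-n^-$.

Normalize $\lambda_o=0$, and define depth and rise on both sides of $o$. We may assume that $n^\pm$ are the first times at which $\lambda\le-P$. On either side, a \emph{hump} is a maximal interval of times, not including $n^\pm$, on which the depth is constant. It has a depth $D$ and a height $d=\max R_j$, and $d\le D$ because $\lambda\le0$. We count the two humps containing $o$ as one.

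Call a hump \emph{rough} if it contains a low time. A hump with more than one time contains a local maximum of $\lambda$, so it is rough. Hence the times between rough humps form descents. If a rough hump contains $k'$ low times, then $d\le W'k'^p$ by the inductive hypothesis.

We need a bound on weights. Suppose that an interval contains a low time and that $\lambda$ oscillates by at most $d$ on it. Then on that interval
\begin{equation}\label{weights}
w_j\le2w+Cd/\sqrt w .
\end{equation}
Indeed, if $w_j>2w$, then by Lemma \ref{regular}(i) the interval contains about $\sqrt w$ consecutive times of level at least $w_j/2$. Along them $\lambda$ changes by at least $c\sqrt w\,w_j$.

Give each rough hump the \emph{shadow} $[D-\frac d{100}-w_*,\ D+6d+w_*]$, and add one last shadow $[0.99P-w_*,P]$. We claim that the shadows cover $[0,P]$. Suppose that $\Delta$ is not covered. We show that $z_o$ is cancelling.

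On either side let $n$ be the first time with $D_n\ge\Delta$, and let $n_0=n-N_2$. By \eqref{weights}, no rough hump of depth at least $\Delta$ begins within $N_2+1$ steps of $n$, for its shadow would contain $\Delta$. The same goes for the endpoint $n^\pm$. Let $D'$ be the depth of the last rough hump before $n$. Its height is less than $\Delta-D'$, so \eqref{weights} gives $w_n\le3w+C(\Delta-D')/\sqrt w$. Therefore
$$
\Delta-D_{n_0}\le\tfrac1{10}w_*+\tfrac1{20}(\Delta-D').
$$
Consequently every earlier rough hump satisfies $D+5.7d+0.8w_*\le D_{n_0}$. In particular $[n_0,n+N_2]$ is a descent.

It remains to check \eqref{launch}. By \eqref{weights}, it holds for times in a rough hump and for the $4C_1$ times before one. It holds for the last $4C_1$ times before $n_0$, since there $w_j\le2w_{n_0}$. Any other time $j$ is followed by $4C_1$ steps of descent, which add at least $C_1w_j$ to the depth. Thus $z_o$ is cancelling. This contradiction proves the claim.

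Order the rough humps by the left endpoints of their shadows. The one containing $o$ comes first, and its shadow ends at $w_*\le W$. Suppose that the humps considered so far contain $k_1$ low times, and that their shadows reach no further than $Wk_1^p$. Unless the last shadow has already been reached, the next hump satisfies
$$
d\le D\le Wk_1^p+\tfrac d{100}+w_* ,
$$
so that $d\le W'k_1^p$. If it contains $k_2$ low times, then $d\le W'\min(k_1,k_2)^p$. Its shadow therefore ends before
$$
Wk_1^p+6.01d+2w_*\le W\big(k_1^p+6.2\min(k_1,k_2)^p\big)\le W(k_1+k_2)^p .
$$
The last inequality holds because $2^p-1>6.2$. In the end $0.99P-w_*\le Wk^p$, and so $P\le W'k^p$.
\end{proof}

\section{Points with unbounded orbits}\label{climb}

We now show that the walk climbs fast enough to outrun cancellation. Fix $0<\eps\le10^{-3}$ and put $\gamma=\eps^2/4$. Let $H_0$ be large and $H_{k+1}=H_k^{1+\eps}$. Let $B=\{H_0\le I<H_0+1\}$. For $z\in B$, let $n_k$ be the first time at which the level is at least $H_k$.

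\begin{prop}\label{good}
All points of $B$ outside a set of area $O(H_0^{-\gamma})$ are \emph{good}, in the sense that the following hold for every $k\ge0$, with $H=H_k$ and $w=H^\eps$.
\begin{enumerate}
\item $n_{k+1}\le H^{2+4\eps}$, and the orbit is regular up to time $n_{k+1}$.
\item All peaks in $[0,n_{k+1}]$ have height at most $P_k=H^{2.92}$.
\item There is a run of $H^{2-\eps}$ consecutive times with levels between $H/4$ and $2H$. For $k=0$ it starts at time $0$, and for $k\ge1$ it ends before $n_k$.
\end{enumerate}
\end{prop}

We use two elementary facts. The first is a counting inequality. Suppose that for $z\in B'\subset B$ the segment $z,\dots,F^{n(z)-1}z$ contains at most $S$ points of $B$. Then $(z,j)\mapsto F^jz$ is at most $S$-to-one, so for $\varphi\ge0$
\begin{equation}\label{count}
\int_{B'}\sum_{j<n(z)}\varphi\circ F^j\,dm\le S\int\varphi\,dm .
\end{equation}
The second concerns rises.
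\begin{itemize}
\item[($\dagger$)] Suppose that the peaks in $[0,n]$ have height at most $P$, and that $\lambda$ drops by more than $P$ along a descent ending at $n$. Then $R_j\le P$ for all $j\le n$.
\end{itemize}
Indeed, a larger rise and the final drop would enclose a higher peak.

\begin{proof}[Proof of Proposition \ref{good}]
At stage $k$ write $H=H_k$ and $H'=H_{k+1}$. Let $U$ be the set of points at which an orbit first reaches level $H/2$ after having been at level at most $H/4$. A visit to $U$ at a positive time is a \emph{trial}. Put $S_k=H_k^{1+\eps}$. We prove by induction that, after discarding a set of area $O(\sum_{i\le k}H_i^{-\gamma})$, the first trial of stage $k$ is preceded by at most $S_k$ visits to $B$. The assertions (i)--(iii) are obtained along the way. For $k=0$ the inductive statement follows from Corollary \ref{facts}(iii) and Theorem \ref{conservative}.

Assume it for $k$, and let $r=\lceil H^{\eps+\gamma}\rceil$. For $y\in U$ let $\Phi(y)$ count the visits to $B$ before the next visit to $U$. Then $\int_U\Phi\,dm\le m(B)$. The return map to $U$ preserves area, and the map from $z$ to its first trial is at most $(S_k+1)$-to-one. So the number of visits to $B$ before the $r$th trial has integral $O(rS_k)$. Outside a set of area $O(H^{-\gamma})$ this number is at most $S_{k+1}=H^{1+2\eps+\eps^2}$.

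Let $n^*$ be the earlier of $n_{k+1}$ and the $r$th trial. Apply \eqref{count} with $S=S_{k+1}$ and Markov's inequality. Outside a further set of area $O(H^{-\gamma})$ we find:
\begin{itemize}
\item there are at most $H^{1+4\eps}$ low times before $n^*$;
\item $n^*\le H^{2+4\eps}$;
\item up to time $n^*$, the orbit avoids the negligible sets of Lemma \ref{regular}, Corollary \ref{facts}(i) and Theorem \ref{peaks}, and its level is never within $e^{-\ell}$ of $H/4$, $H/2$ or $H'$.
\end{itemize}
By Theorem \ref{peaks}, the peaks in $[0,n^*]$ have height at most $CH^\eps H^{2.9(1+4\eps)}\le P_k$. Each trial up to $n^*$ is immediately preceded by $H^{2-\eps}$ times with levels in $(H/4,H/2)$. This gives (iii) for $k\ge1$. For $k=0$, (iii) follows directly from Corollary \ref{facts}(i).

Let $E$ be the set of remaining points whose $r$th trial comes before $n_{k+1}$. We must show that $m(E)=O(H^{-\gamma})$. Fix $j\le r$ and $z\in E$, and let $n$ be the time of the $j$th trial. Choose $v$ with $|v_n|<|v_{n-1}|$. By Lemma \ref{hyp}(i), the run before $n$ is a descent, along each half of which $\lambda$ drops by at least $cH^{3-\eps}\gg P_k$. By ($\dagger$) all rises up to time $n$ are at most $P_k$. Hence $n-N_1-1$ is a launch time.

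By Lemma \ref{launchlem}(i) at time $n-1$, followed by one more step, $z$ lies on a segment in a coordinate direction which $F^n$ maps onto a standard curve. The levels of all points of this segment agree up to small errors until time $n$. So they all have their $j$th trial at time $n$, before reaching $H'$. Let $V_j$ be the set of points in $\{|I-H_0|\le2\}$ that reach level $H'$ after exactly $j$ trials. By Corollary \ref{facts}(ii), $V_j$ contains a proportion at least $cH^{-\eps}$ of the segment. The covering lemma on lines gives $m(V_j)\ge cH^{-\eps}m(E)$. The sets $V_j$ are disjoint, so $m(E)\le CH^\eps/r\le CH^{-\gamma}$.

Outside $E$ we have $n^*=n_{k+1}$. This proves (i) and (ii). The first trial of stage $k+1$ comes no later than $n_{k+1}$, so the induction is complete.
\end{proof}

Let $m_k$ be the middle of the $k$th run in Proposition \ref{good}(iii).

\begin{cor}\label{vector}
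At each good point there is a unit vector $v$ for which $[0,m_0]$ is a descent and
$$
D_j\ge H_k^{3-2\eps},\qquad R_j\le H_k^{2.93}\qquad\text{for }m_k\le j\le m_{k+1},\ k\ge0 .
$$
\end{cor}

\begin{proof}
Choose a vector for which the $l$th run is a descent. If the first half of the $k$th run is a descent, then ($\dagger$) gives $R_j\le P_k\le H_{k-1}^{2.93}$ for $j\le m_k$. Then the first half of the preceding run is also a descent. Otherwise $\lambda$ would rise by $cH_{k-1}^{3-\eps}$ along its second half. By downward induction, the first halves of all runs up to the $l$th are descents. Let $l\to\infty$ and take a limit of these vectors.
\end{proof}

\section{The chaotic sea}

Along a good orbit we may apply Lemma \ref{regular}(ii) with the weights $w_j=2H_0$ for $j<m_0$, and $w_j=2H_{k+1}$ for $m_k\le j<m_{k+1}$. By Corollary \ref{vector},
\begin{equation}\label{sum}
\Lambda:=\sum_j(j+1)\exp(4C_0w_j+3R_j-D_j/5)\le e^{CH_0}.
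\end{equation}
The same bound holds if the orbit is started at a bounded time $N$. For fixed $H_0$ we also have, uniformly as $D_j\to\infty$,
\begin{equation}\label{tempered}
|v_j|=e^{-D_j(1+o(1))},\qquad B_j=e^{2D_j(1+o(1))},\qquad D_{j+1}=D_j(1+o(1)).
\end{equation}

\begin{lem}\label{stable}
Through each good point $z$ passes a \emph{stable curve} $W(z)$. It is a graph over $|t-t(z)|<\rho(t(z))/2$, along which $I+\psi(t)$ has small derivative, and
$$
\operatorname{diam}F^nW(z)\le e^{-cH_0-n}\qquad(n\ge1).
$$
\end{lem}

\begin{proof}
We first construct a local curve at time $N$, which we renumber as $0$. In the coordinates \eqref{shear}, a nearby orbit satisfies
$$
p_{j+1}=p_j+b_jq_j+\mathcal P_j,\qquad q_{j+1}=q_j+\mathcal Q_j .
$$
At distance $\delta$ from $z_j$ we have $|\mathcal P_j|\le e^{2C_0w_j}\delta^2/|v_j|$ and $|\mathcal Q_j|\le e^{2C_0w_j}\delta^2|v_j|$. Let $\varrho=10^{-4}\Lambda^{-2}$, and consider the ball of complex sequences with
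$$
|p_j|<2\varrho,\qquad|q_j|<\varrho\,e^{-5D_j/2}/10\Lambda .
$$
On it $\delta\le3\varrho|v_j|$. For $|p_*|<\varrho$, map this ball by
$$
p_j\mapsto p_*+\sum_{i<j}(b_iq_i+\mathcal P_i),\qquad q_j\mapsto-\sum_{i\ge j}\mathcal Q_i .
$$
By \eqref{sum}, the new $|q_j|$ is at most $9\varrho^2\Lambda e^{-5D_j/2}$, and the new $|p_j|$ is at most $1.2\varrho$. So the ball is mapped holomorphically and strictly into itself. By \cite{EH} there is a unique fixed point. It depends holomorphically on $p_*$ and is real for real $p_*$.

We obtain a disk of radius $\varrho\ge e^{-CH_0}$, tangent to $v$, whose orbits stay within $3\varrho|v_j|$ of $z_j$. The constant $C$ does not depend on $N$. For a suitable $N$, the mirror version of Lemma \ref{disks} shows that $F^{-N}$ maps the middle of this disk over the required graph. The bound on diameters follows from Corollary \ref{vector} and Proposition \ref{good}(i).
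\end{proof}

Fix a point of an entry section with large level $H$ and $\dist(t,\Sigma)\ge H^{-\gamma/8}$. Let $Q$ be the square of side $H^{-\gamma/4}$ about it in the coordinates $(I+\psi(t),I)$. Then $m(Q)\ge cH^{-5\gamma/8}$. So all but a proportion $O(H^{-\gamma/8})$ of $Q$ consists of points that are good, with $H_0$ the integer part of their level. In these coordinates their stable curves are nearly vertical and cross $3Q$.

\begin{lem}\label{gap}
For good points $z,z'\in Q$, the largest distance from a point of $W(z)\cap2Q$ to $W(z')$ is at most $C(H)$ times the smallest.
\end{lem}

\begin{proof}
Constants may now depend on $H$. We may assume that the curves come close to each other. Since $F^N$ is bi-Lipschitz near $W(z)$, it suffices to compare the horizontal gaps between the two local curves of the previous proof. The radii $\delta_j=e^{-D_j/5}/100\Lambda$ form a tube, and the orbits on the local curve of $z$ stay within $\delta_j/2$ of its center. We mark the data of $z'$ with primes.

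Let $y,y'$ lie on the two curves, at a sufficiently short horizontal distance $\delta>0$. Let $n$ be the first time with $e^{-D_n}\le\delta^{0.7}$. By Lemma \ref{tubelem} and \eqref{tempered}, the orbits of $y$ and $y'$ are within $C\delta e^{1.1D_j}\le\delta_j/2$ of each other for $j\le n$. Hence
\begin{equation}\label{qgap}
|q_n(y')-q_n(y)|\asymp\delta .
\end{equation}
The same is true, with the same $n$, for any pair with a shorter gap.

The orbit of $y'$ lies in both tubes. Lemma \ref{tubelem} therefore gives
$$
ce^{0.99D_n}\le\|DF^n(y')\|\le Ce^{1.1D_n'} .
$$
So at time $n$ both curves have diameter $O(e^{-0.89D_n})$. Along each of them $q_n$ varies by $O(e^{-1.8D_n})=o(\delta)$. By \eqref{qgap}, every shorter gap is at least $c\delta$. Since the gap varies continuously along the curves, the lemma follows.
\end{proof}

Now apply $\sigma$, and carry the resulting curves from the exit sections back by Proposition \ref{kick}. We find that all but a proportion $O(H^{-\gamma/8})$ of $Q$ also has \emph{unstable curves}. These are nearly horizontal, cross $3Q$, and satisfy the analogues of Lemmas \ref{stable} and \ref{gap}.

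\begin{prop}\label{hopf}
Every $g$-invariant set contains or misses almost all of the union of the stable curves of good points in $Q$.
\end{prop}

\begin{proof}
We use Hopf's argument. Label the stable and unstable curves by their intersections with the axes of $Q$. By Lemma \ref{gap}, the label of a curve and the position along it are bi-Lipschitz coordinates on the union of either family. Also, the two labels are Lipschitz functions of the point where a stable and an unstable curve cross. So a null set contains the crossing point for only a null set of pairs of labels.

Let $\varphi_0\ge0$ be a Lipschitz function supported in $3Q$ and equal to $1$ on $2Q$, and let $\varphi$ be Lipschitz. By the ratio ergodic theorem, the forward and backward limits of
$$
\sum_j(\varphi\varphi_0)\circ g^j\Big/\sum_j\varphi_0\circ g^j
$$
exist and agree almost everywhere in $2Q$. They equal the conditional expectation of $\varphi$ on the invariant sets, with respect to $\varphi_0m$. By Lemma \ref{stable}, the forward limit is constant on stable curves and the backward limit is constant on unstable curves. Both sets of labels have positive length. Hence the forward limit takes a single value on almost all the stable curves. Finally, approximate the indicator of an invariant set by Lipschitz functions in $L^1(\varphi_0m)$.
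\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Conservativity is Theorem \ref{conservative}. By Proposition \ref{hopf}, each square $Q$ is nearly filled by one ergodic component of $g$. Squares that overlap substantially have the same component. So for each entry section and each interval of $[0,1]-\Sigma$, a single component fills the corresponding part of $\{H\le I\le H+1\}$ up to area $O(H^{-c})$, for all large $H$.

These finitely many components coincide. Indeed, by the proof of Lemma \ref{walk}, $F$ carries a definite proportion of each such part into every interval of the next section, with a bounded change of level. The set $\Gamma$ cuts the torus into two triangles, and the corner passages link the three sections in each triangle cyclically. Since $\prod\chi$ takes both signs, the kicks link the two triangles. Call the common component $\sea$. Then
\begin{equation}\label{density}
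m(\{H\le I\le H+1\}-\sea)=O(H^{-c}),
\end{equation}
and in particular $m(\sea)=\infty$.

Consider the disk of radius $R$. The points with $\min(|X|,|Y|,|Z|)<R/\Lambda$ make up a proportion $O(1/\Lambda)$ of it. The others lie on corner passages of level $2\log R+O(\log\Lambda)$, which take at most $R\Lambda^C$ iterates. By \eqref{density}, those outside $\sea$ have area $O(R\Lambda^C(\log R)^{-c})$. Lebesgue measure is $|Z|\,m\le CR\,m$. Taking $\Lambda$ to be a small power of $\log R$ proves (ii).

By \eqref{f}, the set $f(\sea)$ also has density one. It is an ergodic component of $g$, so it equals $\sea$ up to a null set. This proves (i), and (iv) was explained in Section 2.

For (iii), cut a square $Q$ into its upper and lower halves. Consider the good points $z\in Q$ such that, for some $n\ge1$, the curve $F^nW(z)$ meets the boundary of one of the halves. By Lemma \ref{stable} and the invariance of area, they form a set of area $O(e^{-cH})$, much less than $m(Q)$. So there is a family of stable curves, of positive area, each of which crosses both halves while none of its future images is cut. Almost all of this family lies in $\sea$, by Proposition \ref{hopf}.

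Under the first return map of $g$ to $Q\cap\sea$, all points of such a curve have the same future itinerary with respect to the two halves. If this partition had entropy zero, the future itinerary would determine the present half almost everywhere. By Fubini's theorem in the bi-Lipschitz coordinates above, it does not. Thus $g|_\sea$ has positive Krengel entropy.

The same then holds for $f$. Indeed, $g$ is induced by the product of $f$ with the flip on two points, and a two point extension of a return map has the same entropy as that map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $z$ be good and $n$ large. Suppose that the first $n$ iterates of $f$ contain $j$ complete steps of $F$, where $m_k\le j<m_{k+1}$. A passage at level $I$ takes about $e^{I/2}$ iterates. So Proposition \ref{good} gives $H_k/9\le\log n\le2H_{k+1}$. By Corollary \ref{vector} and Lemma \ref{regular}(ii),
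$$
\tfrac12H_k^{3-2\eps}\le-\lambda_j\le\log\|DF^j(z)\|\le2C_0H_{k+1}\,j\le H_k^{3+6\eps}.
$$
The incomplete last step and the change to Euclidean coordinates alter this logarithm by $O(H_{k+1})$. Hence all limit points of
$$
\frac{\log\log\|Df^n(z)\|}{\log\log n}
$$
lie within $10\eps$ of $3$. This property is invariant. For each $\eps$ it holds on a subset of $\sea$ of positive area, by Proposition \ref{good} and \eqref{density}. By ergodicity it holds almost everywhere on $\sea$. Now let $\eps\to0$.
\end{proof}

\end{document}
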